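\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Id}{Id}

\title{On interior regularity estimates for the Boltzmann equation without cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Imbert and Silvestre asked whether their conditional regularity estimates for the non-cutoff Boltzmann equation remain true when the mass, energy and entropy densities are controlled only in one space-time cylinder. For hard and moderately soft potentials, we show that the estimates hold inside the cylinder if $\gamma>1$. If $\gamma\le1$, they hold with constants that also depend on velocity moments integrated over the cylinder. A counterexample shows that this dependence cannot be removed when $\gamma\le 1$ and $s<1/2$, which covers all three-dimensional inverse power laws in our range. The main step is a local pointwise bound by integrals of macroscopic quantities. It relies on commutators of rotations in velocity, an idea taken from the Landau equation with Maxwell molecules.
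\end{abstract}

\section{Introduction}

\subsection{Background and main results}

The density $f(t,x,v)\ge0$ of a dilute gas in dimension $d\ge2$ obeys the Boltzmann equation
\begin{equation}\label{eq:boltz}
\T f=Q(f,f),\qquad \T:=\partial_t+v\cdot\nabla_x .
\end{equation}
The collision operator acts on the velocity variable by
\[
Q(g,h)(v)=\int_{\R^d}\int_{\mathbb S^{d-1}}B\,\big[g(w')h(v')-g(w)h(v)\big]\,d\sigma\,dw,
\qquad v',w'=\frac{v+w}2\pm\frac{|v-w|}2\sigma .
\]
If $\vartheta$ is the angle between $v-w$ and $\sigma$, the non-cutoff kernels are
\[
B=|v-w|^\gamma b(\cos\vartheta),\qquad b(\cos\vartheta)\approx\vartheta^{-(d-1)-2s}.
\]
Throughout the paper we assume
\begin{equation}\label{eq:range}
0<s<1,\qquad 0<\gamma+2s\le2,\qquad\text{and }\gamma>-1\text{ if }d=2 .
\end{equation}
The density, mean velocity, temperature and moments are the functions of $(t,x)$ given by
\[
\rho=\int f\,dv,\qquad \rho u=\int vf\,dv,\qquad \rho\theta=\frac1d\int|v-u|^2f\,dv,\qquad M_q=\int\jap v^qf\,dv,
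\]
where $\jap v^2=1+|v|^2$. The conditional regularity theory of \eqref{eq:boltz} starts from the hydrodynamic bounds
\begin{equation}\label{eq:H}
\rho\ge\Lambda^{-1},\qquad M_2\le\Lambda,\qquad \int f\log f\,dv\le\Lambda .
\end{equation}
Imbert and Silvestre \cite{IS22} proved that if a periodic solution satisfies \eqref{eq:H} for all $(t,x)$, then at positive times all its derivatives are bounded and decay faster than any power of $|v|$. The constants do not depend on the initial data if $\gamma>0$, and depend only on its pointwise decay if $\gamma\le0$.

They then asked whether this phenomenon is local \cite[Section 1.2.3, Problem 1]{IS22}. Write
\[
\Omega_r=(-r,0]\times B_r\subset\R_t\times\R^d_x .
\]
\emph{If \eqref{eq:H} holds in $\Omega_1$, do the same estimates hold in $\Omega_{1/2}$?} This matters for locating singularities. The global theorem says that a singularity forces \eqref{eq:H} to fail somewhere, but it does not say where.

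We show that the answer changes at $\gamma=1$. By a \emph{solution in $\Omega_1$} we mean a smooth $f\ge0$ that solves \eqref{eq:boltz} in $\Omega_1\times\R^d$ and decays rapidly in $v$ with all its derivatives, locally uniformly in $(t,x)$. These properties are used only qualitatively. No initial or boundary condition is imposed.

\begin{theorem}\label{thm:main}
Let $f$ be a solution in $\Omega_1$ that satisfies \eqref{eq:H} in $\Omega_1$. For every $q\ge0$ and every derivative $\partial^\beta$ in $(t,x,v)$,
\begin{equation}\label{eq:main}
\sup_{\Omega_{1/2}\times\R^d}\jap v^q|\partial^\beta f|\le C .
\end{equation}
\begin{enumerate}
\item[(i)] If $\gamma>1$, then $C$ depends only on $d$, $B$, $\Lambda$, $q$ and $\beta$.
\item[(ii)] If $\gamma\le1$, then $C$ depends in addition on upper bounds for finitely many of the numbers $\iint_{\Omega_1}M_j\,dx\,dt$, $j\in\mathbb N$.
\end{enumerate}
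\end{theorem}

The extra quantities in (ii) play the role of the tail terms of nonlocal elliptic theory. They cannot be omitted, even if the solution starts at equilibrium.

\begin{theorem}\label{thm:counter}
Let $\gamma\le1$ and $s<1/2$. There exist $\Lambda,c>0$ and $j\in\mathbb N$ with the following property. For every large $R$ there is a solution $f_R$ in $\Omega_1$ that satisfies \eqref{eq:H}, equals the standard Maxwellian for $t\le-3/R$, and obeys
\[
\sup_{\Omega_{1/2}\times\R^d}\jap v^jf_R\ge cR,\qquad \sup_{\Omega_{1/2}\times\R^d}|\partial_t^jf_R|\ge cR .
\]
\end{theorem}

\begin{remark}
For $s<1/2$, the answer to the question is therefore positive if and only if $\gamma>1$. Under \eqref{eq:range}, these are exactly the values of $s$ for which both sides of the threshold occur. Inverse power laws in dimension $3$ have $\gamma=1-4s$, so all those with $\gamma+2s>0$ fall under Theorem~\ref{thm:counter}.
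\end{remark}

The threshold has a simple meaning. A particle of speed $R$ crosses the ball in a time of order $1/R$, and collisions slow it down at a rate of order $R^\gamma$. If $\gamma>1$, fast particles coming from outside are stopped near the boundary. If $\gamma\le1$, they reach the centre.

The core of Theorem~\ref{thm:main} is the following estimate, which has no pointwise hypothesis.

\begin{theorem}\label{thm:point}
For every $k\ge0$ there is $p=p(d,\gamma,s,k)<\infty$ such that, for $0<r_1<r_2\le1$, every solution in $\Omega_1$ satisfies
\[
\sup_{\Omega_{r_1}\times\R^d}\jap v^kf\le C\iint_{\Omega_{r_2}}\big(\rho^p+\rho^{-p}+\theta^{-p}+M_p\big)\,dx\,dt ,
\]
where $C$ depends only on $d$, $B$, $k$ and $r_2-r_1$.
\end{theorem}

Taking $k=d+3$ bounds $M_2$ and the entropy density in $\Omega_{r_1}$. The two pointwise upper bounds in \eqref{eq:H} can thus be replaced by a bound on a single space-time integral. This also bears on Problem 3 of the same list in \cite{IS22}, which asks for weaker conditions than \eqref{eq:H}.

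\subsection{Literature review and discussion}

\noindent\textbf{Conditional regularity.} The theorem of \cite{IS22} combines an $L^\infty$ bound \cite{Sil}, pointwise decay estimates \cite{IMS}, and local H\"older and Schauder estimates \cite{ISholder,ISschauder}. The first two ingredients come from maximum principles over the whole torus, and they are the obstacle to localization. In bounded domains, $L^\infty$ and decay estimates were proved by Ouyang and Silvestre \cite{OS} and by Imbert and Loher \cite{IL}. These results require a boundary condition and hydrodynamic bounds in the entire domain. For soft potentials, Henderson, Snelson and Tarfulea \cite{HST2} obtained versions of the regularity estimates that take pointwise decay as an input.

Several works weaken \eqref{eq:H} in the global setting. For hard potentials, Fern\'andez-Real, Ros-Oton and Weidner \cite{FRW} replace the entropy bound by pointwise bounds on directional pressures and on a high moment. Theirs is the closest result to Theorem~\ref{thm:point}. If the constants may depend on the initial data, the entropy bound and the lower bound on $\rho$ can be dropped \cite{HST1}. A recent continuation criterion based on a weighted $L^\infty$ norm is in \cite{GHS}. As far as we know, the question of interior estimates had remained open.

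\medskip
\noindent\textbf{Rotations and directional temperatures.} Our coercivity estimate comes from Tabary's study \cite{Tab} of the entropy production for the Landau equation with Maxwell molecules. There the diffusion is split in two. One part is the spherical Laplacian, written as a sum of squares of the rotation fields $v_i\partial_j-v_j\partial_i$ as in \cite{GS}. The other is a constant matrix proportional to $(\operatorname{Tr}T)\Id-T$, where $T$ is the temperature tensor. Tabary computes the interaction of the two parts through commutators, and suggests in his last remark that the spherical part should compensate for unbalanced directional temperatures.

At the level of coercivity this compensation does occur. If $T$ is a positive multiple of $e_1\otimes e_1$, the constant matrix misses $\partial_1$, but
\begin{equation}\label{eq:comm}
[\partial_2,\,v_1\partial_2-v_2\partial_1]=-\partial_1 .
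\end{equation}
We use an integrated form of \eqref{eq:comm} that makes sense for the Boltzmann operator. Collisions with particles of velocity $w$ control rotations about $w$, and rotations about two different points generate all translations. The resulting constants are polynomial in $\rho^{-1}$, $\theta^{-1}$ and $M_4$. This is why integrals are enough in Theorem~\ref{thm:point}. The passage from commutators to products of flows goes back to H\"ormander \cite{Hor}, and the fractional spherical Laplacian appears in He's sharp bounds \cite{He}.

\medskip
\noindent\textbf{Other ingredients.} De Giorgi's method was applied to kinetic equations in \cite{GIMV}, and to the Boltzmann equation in \cite{ISholder,AMSY,OS,FRW}. Gaining integrability from a Kolmogorov kernel is an idea of Pascucci and Polidoro \cite{PP}. That ellipticity constants need only be integrable is classical for elliptic equations \cite{Tru}. The weighted $L^1$ estimates of Section~\ref{sec:counter} are in the spirit of \cite{DM}.

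\subsection{Notation and layout}

The constants $C,c>0$ and the exponents $N,m$ may change from line to line. Unless we say otherwise, they depend only on $d$, $B$ and the exponents fixed in the statement. Singular angular integrals are limits of integrals over $\{\vartheta>\delta\}$. We use two standard iteration lemmas \cite[Lemmas 6.1 and 7.1]{Giu}.
\begin{enumerate}
\item[(I1)] If $E\ge0$ is bounded on $[a_1,a_2]$ and $E(x)\le\frac12E(y)+A|x-y|^{-N}$ whenever $x<y$, then $E(a_1)\le C_NA(a_2-a_1)^{-N}$. The same holds with the interval reversed.
\item[(I2)] If $a\ge0$ is non-increasing on $[1,2]$ and $a(L)\le A(L-\ell)^{-N}a(\ell)^{1+\eps}$ whenever $\ell<L$, then $a(2)=0$, provided $a(1)$ is small in terms of $A,N,\eps$.
\end{enumerate}

Section~\ref{sec:prop} contains elementary facts on $Q$, and Section~\ref{sec:coer} the coercivity estimate. Theorems~\ref{thm:point}, \ref{thm:main} and \ref{thm:counter} are proved in Sections~\ref{sec:point}, \ref{sec:reg} and \ref{sec:counter} respectively. The only substantial results that we quote are the local linear estimates of Imbert and Silvestre, stated in Proposition~\ref{prop:IS}.

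\section{Properties of the collision operator}\label{sec:prop}

In this section and the next, $(t,x)$ is fixed. Since $Q(f,f)$ depends on $b$ only through $b(\cos\vartheta)+b(-\cos\vartheta)$, we assume from now on that $b$ is supported in $\{\vartheta\le\pi/2\}$. The first lemma is a form of the cancellation lemma of \cite{ADVW}; see also \cite{Sil}.

\begin{lemma}\label{lem:rep}
We have $Q(g,h)=\mathcal L_gh+c_gh$, where $c_g=C_b\,g*|\cdot|^\gamma$ and
\begin{align}
\mathcal L_gh(v)&:=\iint B\,g(w')\big(h(v')-h(v)\big)\,d\sigma\,dw\nonumber\\
&=\int g(w)|v-w|^\gamma\int_0^1\tilde b(\lambda)\fint\big[h(v+\lambda|v-w|\nu)-h(v)\big]\,d\nu\,d\lambda\,dw .\label{eq:rep}
\end{align}
Here $\tilde b(\lambda)\approx\lambda^{-1-2s}$, and the mean is over unit vectors $\nu\perp v-w$. For $2s<a\le2$,
\begin{equation}\label{eq:Lbound}
|\mathcal L_gh|\le C\|h\|_{C^a(\R^d)}\,|g|*|\cdot|^{\gamma+2s}.
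\end{equation}
\end{lemma}

\begin{proof}
Write $v-w=r\omega$ and fix $\vartheta$. Then $v-w'=r\cos(\vartheta/2)\,\omega'$ and $v'-v=r\sin(\vartheta/2)\,\nu$, where $(\omega',\nu)$ is an orthonormal pair. By rotation invariance this pair is uniformly distributed. Taking $w'$ as the new variable produces the factor $\cos^{-d-\gamma}(\vartheta/2)$, and $\lambda=\tan(\vartheta/2)$ gives \eqref{eq:rep}. The same change of variables gives $\iint B(g(w')-g(w))=c_g$, with $C_b=\int b\,(\cos^{-d-\gamma}(\vartheta/2)-1)\,d\sigma<\infty$. By the symmetry $\nu\to-\nu$, the mean in \eqref{eq:rep} is bounded by $C\|h\|_{C^a}\min(1,\lambda|v-w|)^a$, which gives \eqref{eq:Lbound}.
\end{proof}

Exchanging pre- and post-collisional velocities gives the weak form
\begin{equation}\label{eq:weak}
\int Q(g,h)\psi\,dv=\iint g(w)h(v)\mathcal A_w\psi(v)\,dv\,dw,\qquad \mathcal A_w\psi(v):=\int B\big(\psi(v')-\psi(v)\big)d\sigma .
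\end{equation}
At fixed $\vartheta$, the vector $v'-v$ has length $|v-w|\sin(\vartheta/2)$ and mean $-\sin^2(\vartheta/2)(v-w)$. Taylor's formula therefore yields
\begin{equation}\label{eq:Abound}
\int f(w)|\mathcal A_w\psi|\,dw\le C\|\psi\|_{C^2}V_f,\qquad V_f:=f*\big(|\cdot|^\gamma+|\cdot|^{\gamma+2}\big).
\end{equation}
Note that $0\le c_f\le CV_f$. The Dirichlet form of the equation is
\[
\mathcal D(h):=\iiint B\,f(w)\big(h(v')-h(v)\big)^2\,d\sigma\,dv\,dw .
\]

\begin{lemma}\label{lem:trunc}
Let $G\in C^2_b(\R^d)$, and suppose that $h=G_+$ has compact support. There is $0\le\Gamma\in L^1(\R^d)$ with $\int\Gamma\ge\mathcal D(h)$ such that, for all $\psi\in C_b^2(\R^d)$,
\[
2\int h\,Q(f,G)\,\psi=\iint f(w)h^2(v)\mathcal A_w\psi(v)\,dv\,dw+\int c_fh^2\psi-\int\Gamma\psi .
\]
\end{lemma}

\begin{proof}
With $G_-=h-G\ge0$, set
\[
\Gamma(v)=\iint B\,f(w')\big[(h(v')-h(v))^2+2h(v)G_-(v')\big]\,d\sigma\,dw .
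\]
The bracket equals $h^2(v')-h^2(v)-2h(v)(G(v')-G(v))$. Hence $2hQ(f,G)=Q(f,h^2)+c_fh^2-\Gamma$. For the kernel restricted to $\{\vartheta>\delta\}$, the formula now follows from \eqref{eq:weak}. We let $\delta\to0$, using \eqref{eq:Lbound}, \eqref{eq:Abound} and monotone convergence for $\Gamma$. The choice $\psi=1$ shows that $\Gamma\in L^1$. Exchanging pre- and post-collisional velocities gives $\int\Gamma\ge\mathcal D(h)$.
\end{proof}

We need an inequality of Povzner type only for $s<1/2$. In that case $\gamma>-1$ and $\int\vartheta\,b\,d\sigma<\infty$.

\begin{lemma}\label{lem:povzner}
Let $s<1/2$, $k\ge3$, $\mu=\jap\cdot^k$ and $\Psi=\mu(v')-\mu(v)+|\mu(w')-\mu(w)|$. Uniformly in $\delta\in[0,1]$,
\begin{equation}\label{eq:povzner}
\int_{\vartheta>\delta}B\,\Psi\,d\sigma\le-c\jap v^{k+\gamma}+C\jap w^{k+\gamma}.
\end{equation}
Consequently,
\begin{equation}\label{eq:moments}
\int Q(f,f)\jap v^k\,dv\le-c\rho M_{k+\gamma}+CM_2M_{k+\gamma-2}.
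\end{equation}
\end{lemma}

\begin{proof}
We have $|\Psi|\le C\vartheta|v-w|(\jap v+\jap w)^{k-1}$. This proves \eqref{eq:povzner} in any region $\jap v\le K\jap w$. As $\jap v/\jap w\to\infty$, the ratio $\Psi/\mu(v)$ converges uniformly to $\cos^k(\vartheta/2)+\sin^k(\vartheta/2)-1$, which is negative for $\vartheta>0$. Let $-c_0<0$ be the integral of this limit against $b$ over $\{\vartheta>1\}$. Choose $\vartheta_1$ so small that $\int_{\vartheta<\vartheta_1}b|\Psi|\le c_0\mu(v)/4$ when $\jap w\le\jap v$. Since $b$ is integrable on $\{\vartheta>\vartheta_1\}$, we get $\int_{\vartheta>\delta}b\Psi\le-c_0\mu(v)/2$ for $\jap v\ge K\jap w$ with $K$ large. In that region $|v-w|\approx\jap v$, so \eqref{eq:povzner} follows.

By symmetry, the left side of \eqref{eq:moments} is at most $\iint_{\jap w\le\jap v}f(v)f(w)\int B\Psi\,d\sigma$. We apply \eqref{eq:povzner} and use $\jap w^{k+\gamma}\le\jap w^2\jap v^{k+\gamma-2}$ on this set.
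\end{proof}

\section{Coercivity from rotations}\label{sec:coer}

In this section $h$ is a compactly supported Lipschitz function on $\R^d$. For $g$ on $\mathbb S^{d-1}$ and $w\in\R^d$, define
\[
[g]^2=\iint_{\omega\cdot\sigma\ge0}\frac{|g(\omega)-g(\sigma)|^2}{|\omega-\sigma|^{d-1+2s}}\,d\omega\,d\sigma,
\qquad
\mathcal S_w(h)=\int_0^\infty r^{\gamma+d-1}\,[h(w+r\,\cdot)]^2\,dr .
\]
Thus $\mathcal S_w$ is the energy of a fractional spherical Laplacian centred at $w$.

\begin{lemma}\label{lem:sphere}
We have $\int f(w)\mathcal S_w(h)\,dw\le C\mathcal D(h)$.
\end{lemma}

\begin{proof}
If $v=w+r\omega$, then $v'=w+r(\omega+\sigma)/2$ is symmetric in $\omega$ and $\sigma$. Integrate
\[
|h(w+r\omega)-h(w+r\sigma)|^2\le2|h(w+r\omega)-h(v')|^2+2|h(w+r\sigma)-h(v')|^2
\]
against $f(w)r^{\gamma+d-1}b(\omega\cdot\sigma)$. Each term on the right gives $2\mathcal D(h)$.
\end{proof}

By \eqref{eq:range}, we can fix $\kappa$ with $\max(0,-\gamma)<\kappa<\min(2s,d-1)$. We use two inequalities on the sphere:
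\begin{align}
\|g\circ O-g\|_{L^2}^2&\le C|O-\Id|^{2s}[g]^2 &&\text{for }O\in SO(d),\ |O-\Id|\le\tfrac12,\label{eq:S1}\\
\int|\omega-z|^{-\kappa}g^2\,d\omega&\le\eta[g]^2+C(1+\eta^{-N})\|g\|_{L^2}^2&&\text{for }z\in\R^d,\ \eta>0.\label{eq:S2}
\end{align}
For \eqref{eq:S1}, insert $g(\sigma)$ between $g(O\omega)$ and $g(\omega)$, and average over the cap $|\sigma-\omega|\le|O-\Id|$. For \eqref{eq:S2}, choose $\kappa<2s'<\min(2s,d-1)$. The weight is bounded in $L^{(d-1)/(2s')}(\mathbb S^{d-1})$ uniformly in $z$, so the H\"older and Sobolev inequalities bound the left side by $C\|g\|_{H^{s'}}^2$. It remains to interpolate $H^{s'}$ between $L^2$ and $H^s$.

Set $\alpha=s\kappa/8$ and
\[
\mathcal N(U)=\sup_{y\ne0}|y|^{-\alpha}\int|U(v+y)-U(v)|\,dv .
\]
The next lemma is the integrated form of \eqref{eq:comm}.

\begin{lemma}\label{lem:two}
Let $R\ge1$, $|w_1|,|w_2|\le R$ and $|w_1-w_2|\ge1/R$. For $0<\eps\le1$,
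\[
\sup_z\int|v-z|^{-\kappa}h^2\,dv+\mathcal N(h^2)\le CX,\qquad
X:=\eps\sum_{i=1,2}\mathcal S_{w_i}(h)+\Big(\frac R\eps\Big)^N\int\jap v^2h^2\,dv .
\]
\end{lemma}

\begin{proof}
\emph{The singular weight.} The two sets $\{|v-w_i|\ge1/(2R)\}$ cover $\R^d$. On each sphere $|v-w_i|=r\ge1/(2R)$, apply \eqref{eq:S2} with $\eta=\eps r^{\gamma+\kappa}$, and integrate against $r^{d-1-\kappa}dr$. Since $\gamma+\kappa>0$, this bounds the first term by $CX$.

\emph{Rotations.} For an isometry $g$ of $\R^d$, let $\Delta(g)=\|h^2\circ g-h^2\|_{L^1}$. Then
\[
\Delta(gg')\le\Delta(g)+\Delta(g'),\qquad\Delta(g^{-1})=\Delta(g),\qquad\Delta(g)\le2X .
\]
Let $g_i^O(v)=w_i+O(v-w_i)$ and $\tau=|O-\Id|$. We claim that
\begin{equation}\label{eq:rot}
\Delta(g_i^O)\le C\tau^{2\alpha}X .
\end{equation}
We may assume $0<\tau\le1/2$. The ball $|v-w_i|\le\tau^{s/2}$ is invariant under $g_i^O$. By the first step it contributes at most $C\tau^{s\kappa/2}X$. Outside this ball, the invariant weight $|v-w_i|^{-\gamma}$ is at most $C\tau^{-s}R^2\jap v^2$, because $|\gamma|<2$. By Cauchy--Schwarz and \eqref{eq:S1}, the exterior contributes at most
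\[
C\big(\tau^{2s}\mathcal S_{w_i}(h)\big)^{1/2}\Big(\tau^{-s}R^2\int\jap v^2h^2\Big)^{1/2}\le C\tau^{s/2}X .
\]
Since $\kappa<2$, this proves \eqref{eq:rot}.

\emph{Translations.} The map $g_1^O\circ(g_2^{O})^{-1}$ is the translation by $(O-\Id)(w_2-w_1)$. Write $w_2-w_1=\ell e$ with $\ell>0$ and $|e|=1$, and let $e'\perp e$ be a unit vector. The rotations of angle $\pm\tau$ in the plane $(e,e')$ produce translations $y_\pm$ with
\[
y_+-y_-=2\ell\sin(\tau)\,e',\qquad y_++y_-=-4\ell\sin^2(\tau/2)\,e .
\]
Hence every translation by $y$ with $|y|\le\ell$ is a product of at most eight rotations about $w_1$ or $w_2$, with angles at most $C(|y|/\ell)^{1/2}$. By \eqref{eq:rot}, $\Delta(\cdot+y)\le C(|y|/\ell)^\alpha X$. This bound is trivial for $|y|>\ell$. So $\mathcal N(h^2)\le CRX$. Replacing $\eps$ by $\eps/R$ and increasing $N$ removes the factor $R$.
\end{proof}

It remains to average over the two centres. Set
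\[
\Theta=1+\rho^{-1}+\theta^{-1}+M_4 .
\]

\begin{prop}[Coercivity]\label{prop:coer}
There is $N=N(d,\gamma,s)\ge1$ such that, for $0<\eps\le1$,
\[
\int V_fh^2\,dv+\mathcal N(h^2)\le\eps\mathcal D(h)+C\Big(\frac\Theta\eps\Big)^N\int\jap v^4h^2\,dv .
\]
\end{prop}

\begin{proof}
We have $\iint f(w_1)f(w_2)|w_1-w_2|^2=2d\rho^2\theta\ge4\Theta^{-3}$. The pairs with $|w_1-w_2|<1/R$ contribute at most $\Theta^2R^{-2}$. Those with $\max|w_i|>R$ contribute at most $8\rho M_4R^{-2}\le8\Theta^2R^{-2}$. Take $R=3\Theta^3$. The remaining pairs satisfy the hypotheses of Lemma~\ref{lem:two} and contribute at least $3\Theta^{-3}$. Their $f\otimes f$ measure is therefore at least $3\Theta^{-3}/(2R)^2=\Theta^{-9}/12$.

Averaging Lemma~\ref{lem:two} over these pairs and using Lemma~\ref{lem:sphere}, we find
\[
\sup_z\int|v-z|^{-\kappa}h^2+\mathcal N(h^2)\le C\eps\Theta^{10}\mathcal D(h)+C(\Theta/\eps)^N\int\jap v^2h^2 .
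\]
Since $|z|^\gamma+|z|^{\gamma+2}\le C(|z|^{-\kappa}+|z|^4)$, we also have
\[
\int V_fh^2\le C\Theta\Big(\sup_z\int|v-z|^{-\kappa}h^2+\int\jap v^4h^2\Big).
\]
We conclude by replacing $\eps$ with $c\eps\Theta^{-11}$.
\end{proof}

\section{The local pointwise bound}\label{sec:point}

Regularity in $v$ has to be converted into integrability in $(t,x,v)$. We do this in $L^1$, where the crude bound \eqref{eq:Abound} suffices. Let $p_0=12d/\alpha$.

\begin{lemma}\label{lem:gain}
Let $U\ge0$ be $C^1$ with compact support in $(-1,0]\times\R^d\times\R^d$. Suppose that, for almost every $(t,x)$ and all $\psi\in C_b^2(\R^d)$,
\[
\Big|\int(\T U)\,\psi\,dv\Big|\le J(t,x)\|\psi\|_{C^2},\qquad\mathcal N\big(U(t,x,\cdot)\big)\le J(t,x).
\]
Then $\|U\|_{L^{1+1/p_0}}\le C\|J\|_{L^1}$.
\end{lemma}

\begin{proof}
Extend $U$ and $J$ by zero to $t\le-1$, and let $j(t)=\int J\,dx$. Take $\zeta\in C_c^\infty(\R^{2d})$ with $\|\zeta\|_{L^{p_0}}\le1$. The problem
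\[
\partial_\tau\psi_\tau=v\cdot\nabla_x\psi_\tau+\tau^{-1/2}\Delta_v\psi_\tau,\qquad\psi_0=\zeta,
\]
is solved by
\[
\psi_\tau(x,v)=\iint\zeta\big(x+\tau v+\tau^{5/4}\xi,\,v+\tau^{1/4}y\big)K(\xi,y)\,d\xi\,dy .
\]
Here $K$ is the non-degenerate Gaussian with Fourier transform $\widehat K(k,\eta)=\exp(-\int_0^1\lambda^{-1/2}|\eta+\lambda k|^2d\lambda)$, as one checks on plane waves. On the first factor of the integrand, $\nabla_v$ acts as $\tau^{-1/4}(\nabla_\xi+\nabla_y)$. Integration by parts and H\"older's inequality give
\[
\|\nabla_v^i\psi_\tau\|_{L^\infty}\le C\tau^{-i/4-3d/(2p_0)}=C\tau^{-i/4-\alpha/8},\qquad i=0,1,2 .
\]
Let $U_\eps$ be a mollification of $U$ in $v$ at scale $\eps=\tau^{1/4}$. Then $\|U-U_\eps\|_{L^1_v}\le C\eps^\alpha J$ and $\|\Delta_vU_\eps\|_{L^1_v}\le C\eps^{\alpha-2}J$. Therefore $|\int U\Delta_v\psi_\tau\,dv|\le C\tau^{-1/2+\alpha/8}J$. For $0<\tau\le1$ we obtain
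\begin{align*}
\Big|\frac d{d\tau}\iint U(t-\tau)\psi_\tau\Big|
&=\Big|\iint\big[-(\T U)(t-\tau)\,\psi_\tau+\tau^{-1/2}U(t-\tau)\Delta_v\psi_\tau\big]\Big|\\
&\le C\tau^{-1+\alpha/8}j(t-\tau).
\end{align*}
Integrate over $\tau\in(0,1)$, take the supremum over $\zeta$, and integrate in $t$. This gives $\int\|U(t)\|_{L^{p_0'}}dt\le C\|J\|_{L^1}$. The hypothesis with $\psi=1$ gives $\sup_t\|U(t)\|_{L^1}\le\|J\|_{L^1}$. The lemma follows from $\iint U(t)^{1+1/p_0}\le\|U(t)\|_{L^{p_0'}}\|U(t)\|_{L^1}^{1/p_0}$.
\end{proof}

In the De Giorgi iteration below, the errors due to the cut-off, to large velocities and to degenerate ellipticity are all collected in one weight $W$. We only need a high power of $W$ to be integrable on a level set.

\begin{proof}[Proof of Theorem~\ref{thm:point}]
We may assume that the right side is finite. Let $0\le\chi\le1$ be smooth, equal to $1$ on $\Omega_{r_1}$, and with compact support in $\Omega_{r_2}$. Set
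\[
P=2(p_0+1),\qquad\phi=\jap v^{-k},\qquad S=\sup\chi^Pf/\phi\in(0,\infty),\qquad g=4\chi^Pf/S .
\]
Thus $\sup g/\phi=4$. For $L\in[1,2]$, and with $N$ from Proposition~\ref{prop:coer}, define
\[
h_L=(g-L\phi)_+,\qquad A_L=\{h_L>0\},\qquad W=\chi^{-1}\Theta^N\jap v^4,\qquad a(L)=\iiint_{A_L}W .
\]
The functions $h_L$ have compact support and are bounded by $4$. Moreover,
\[
\T(g-L\phi)=Q(f,g-L\phi)+F_L,\qquad F_L=LQ(f,\phi)+P\chi^{-1}(\T\chi)\,g .
\]
By \eqref{eq:Lbound}, $|F_L|\le CV_f\phi+CW$ on $A_L$.

\emph{Step 1: the energy estimate.} Let $\Gamma_L$ be given by Lemma~\ref{lem:trunc} for $G=g-L\phi$, and set
\[
E(L)=\iiint\big(V_fh_L^2+|F_L|h_L\big).
\]
This function is bounded on $[1,2]$, because $f$ is smooth and decays rapidly. Integrate the identity $\T h_L^2=2h_LQ(f,G)+2h_LF_L$, and use Lemma~\ref{lem:trunc} with $\psi=1$. The boundary term at $t=0$ is non-negative, so
\begin{equation}\label{eq:energy}
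\iint\mathcal D(h_L)\,dx\,dt\le\iiint\Gamma_L\le CE(L).
\end{equation}
Let $1\le\ell<L\le2$. On $A_L$ we have $h_L\le h_\ell$ and $\phi\le h_\ell/(L-\ell)$. Hence
\[
E(L)\le\frac C{L-\ell}\iiint V_fh_\ell^2+Ca(\ell).
\]
Apply Proposition~\ref{prop:coer} to $h_\ell$ with $\eps=c(L-\ell)$, and then \eqref{eq:energy} at level $\ell$. For $c$ small,
\[
E(L)\le\tfrac12E(\ell)+C(L-\ell)^{-N-1}a(\ell).
\]
Since $a$ is non-increasing, (I1) gives $E(L)\le C(L-\ell)^{-N-1}a(\ell)$.

\emph{Step 2: the gain of integrability.} By Lemma~\ref{lem:trunc} and \eqref{eq:Abound}, Lemma~\ref{lem:gain} applies to $U=h_L^2$ with
\[
J=C\int\big(\Gamma_L+V_fh_L^2+|F_L|h_L\big)\,dv+\mathcal N(h_L^2).
\]
Proposition~\ref{prop:coer} with $\eps=1$ and \eqref{eq:energy} give $\|J\|_{L^1}\le C(E(L)+a(L))$. Therefore
\begin{equation}\label{eq:gain}
\|h_L^2\|_{L^{1+1/p_0}}\le C(L-\ell)^{-N-1}a(\ell).
\end{equation}

\emph{Step 3: the iteration.} Let $\eta=\iiint_{A_1}(W\phi^{-2})^P$. Then $a(1)\le\eta$. Since $g/\phi>1$ on $A_1$, and the powers of $\chi$ cancel,
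\begin{equation}\label{eq:eta}
\eta\le\iiint_{A_1}\frac g\phi\,(W\phi^{-2})^P\le\frac4S\iint_{\Omega_{r_2}}\Theta^nM_n
\end{equation}
for some integer $n=n(d,\gamma,s,k)\ge4$. On $A_L$ we have $\phi\le2h_{(L+\ell)/2}/(L-\ell)$. H\"older's inequality and \eqref{eq:gain} give
\[
a(L)\le\|\phi^2\|_{L^{1+1/p_0}(A_L)}\,\eta^{1/P}\,|A_L|^{1/P}\le C\eta^{1/P}(L-\ell)^{-N-3}a(\ell)^{1+1/P}.
\]
By (I2), there is $\eta_0>0$ such that $\eta\le\eta_0$ implies $a(2)=0$, that is, $g\le2\phi$. This contradicts $\sup g/\phi=4$. So $\eta>\eta_0$, and \eqref{eq:eta} yields $S\le C\iint_{\Omega_{r_2}}\Theta^nM_n$.

Finally, $\Theta^nM_n\le(1+\rho^{-1}+\theta^{-1}+M_n)^{n+1}$. With $p=2n(n+1)$, Jensen's inequality gives $M_n^{n+1}\le\rho^{n+1/2}M_p^{1/2}\le\rho^{2n+1}+M_p$. Since $1\le\rho^p+\rho^{-p}$, the theorem follows.
\end{proof}

\section{Interior decay and regularity}\label{sec:reg}

In this section $f$ is a solution in $\Omega_1$ that satisfies \eqref{eq:H}, and constants may depend on $\Lambda$. We first show that moments are generated locally when $\gamma>1$.

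\begin{lemma}\label{lem:locmom}
If $\gamma>1$, then $\iint_{\Omega_r}M_q\le C_{q,r}$ for all $q\ge3$ and $r<1$.
\end{lemma}

\begin{proof}
By \eqref{eq:range}, $s<1/2$. From \eqref{eq:moments} and \eqref{eq:H} we get $\int Q(f,f)\jap v^q\le-cM_{q+\gamma}+C$. Let $0\le\chi\le1$ be a cut-off with compact support in $\Omega_1$, equal to $1$ on $\Omega_r$, and let $n=(q+\gamma)/(\gamma-1)$. Testing \eqref{eq:boltz} against $\chi^n\jap v^q$ gives
\[
\iiint\chi^n\jap v^{q+\gamma}f\le C+C\iiint\chi^{n-1}\jap v^{q+1}f .
\]
Since $\chi^{n-1}\jap v^{q+1}=(\chi^n\jap v^{q+\gamma})^{1-1/n}$, Young's inequality absorbs the last term.
\end{proof}

For the derivatives we can afford to lose any power of $|v|$, so ordinary H\"older norms suffice. For $a\ge0$, $q\in\R$ and $1/2\le r<1$, let
\begin{align*}
\|g\|_{a,q,r}&=\sup_{v_0}\,\jap{v_0}^q\|g\|_{C^a(\Omega_r\times B_1(v_0))},\\
|g|_{a,q,r}&=\sup_{v_0}\,\sup_{(t,x)\in\Omega_r}\jap{v_0}^q\|g(t,x,\cdot)\|_{C^a(B_1(v_0))}.
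\end{align*}
Given $a_1<a_2$, $q$ and $m$, interpolation on each set $\Omega_r\times B_1(v_0)$ provides $q'$ such that
\begin{equation}\label{eq:interp}
\|g\|_{a_1,q,r}\le C\|g\|_{a_2,-m,r}^{a_1/a_2}\,\|g\|_{0,q',r}^{1-a_1/a_2}.
\end{equation}
The same holds for $|\cdot|_{a,q,r}$.

\begin{prop}[Local H\"older and Schauder estimates, {\cite[Sections 4 and 5]{IS22}}]\label{prop:IS}
Let $1/2\le r_1<r_2<1$.
\begin{enumerate}
\item[(a)] If $\|f\|_{0,d+3,r_2}\le K$, then $\|f\|_{\eps_0,-m,r_1}\le C(r_2-r_1)^{-m}$ for some $\eps_0>0$.
\item[(b)] If $\|f\|_{\eps,d+3,r_2}\le K$ with $0<\eps<1$, there is $\eps'>0$ such that every smooth, rapidly decaying $g$ satisfies
\[
\|g\|_{s/3,-m,r_1}+|g|_{2s+\eps',-m,r_1}\le\frac C{(r_2-r_1)^m}\Big(\|g\|_{\eps,d+3,r_2}+\|\T g-\mathcal L_fg\|_{\eps,-2,r_2}\Big).
\]
\end{enumerate}
The constants and exponents depend only on $d,B,\Lambda,K$ and, in (b), on $\eps$.
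\end{prop}

This is the content of the cited sections with the sharp weights discarded. We explain the translation, since locality is the point here. Let $\mathcal Q_\varrho=(-\varrho^{2s},0]\times B_{\varrho^{1+2s}}\times B_\varrho$, and let $\mathcal Q^*_\varrho$ be the same set with $v\in\R^d$. For a kinetic integro-differential equation with elliptic kernel and source $h$, the estimates of \cite{ISholder,ISschauder}, recalled in \cite[Section 4]{IS22}, read
\[
\|g\|_{C_\ell^{a_0}(\mathcal Q_{\varrho/2})}\lesssim\|g\|_{L^\infty(\mathcal Q^*_\varrho)}+\|h\|_{L^\infty(\mathcal Q_\varrho)},\qquad
\|g\|_{C_\ell^{2s+a'}(\mathcal Q_{\varrho/2})}\lesssim\|g\|_{C_\ell^{a}(\mathcal Q^*_\varrho)}+\|h\|_{C_\ell^{a'}(\mathcal Q_\varrho)}.
\]
Here $C_\ell$ denotes the kinetic H\"older spaces, $a_0>0$ is small, $0<a<\min(1,2s)$ and $a'=2sa/(1+2s)$. The constants are polynomial in $1/\varrho$ and, for the second estimate, in the $C_\ell^{a'}$ constant of the kernel.

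Around each point $(t_0,x_0,v_0)$, \cite[Section 5]{IS22} provides an affine change of variables after which $\mathcal L_f$ is elliptic uniformly in $v_0$. Ellipticity is checked at fixed $(t,x)$, from \eqref{eq:H} and, if $\gamma<0$, a bound on $c_f$. In case (b), the H\"older constant of the new kernel is at most $CK\jap{v_0}^m$. The linear part of the change of variables and its inverse are polynomially bounded in $\jap{v_0}$.

For $(t_0,x_0)\in\Omega_{r_1}$ and $\varrho=c((r_2-r_1)/\jap{v_0})^{1/(2s)}$, the image of $\mathcal Q^*_\varrho$ lies in $\Omega_{r_2}\times\R^d$. Up to powers of $\jap v$, one has $C^\eps\subset C_\ell^{\eps\min(1,2s)}$ and $C_\ell^{a_0}\subset C^{a_0/3}$, while $C_\ell^{2s+a'}$ controls both $C^{s/3}$ and $C_v^{2s+a'}$. This gives (a) and (b). Lastly, $b$ is not supported in $\{\vartheta\le\pi/2\}$ in \cite{IS22}. This changes $\tilde b$ in \eqref{eq:rep} by an integrable function on $(0,\infty)$. It thus changes $\mathcal L_fg$ by a term of norm $\|\cdot\|_{\eps,-2,r_2}$ at most $CK\|g\|_{\eps,0,r_2}$, which does not affect the statement.

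\begin{proof}[Proof of Theorem~\ref{thm:main}]
Below, ``bounded'' means bounded by a constant of the kind allowed in the theorem.

\emph{Step 1: decay.} Maxwellians minimize the entropy, so $\int f\log f\ge\rho\log(\rho(2\pi e\theta)^{-d/2})$. Hence \eqref{eq:H} implies $\theta\ge c$. The integrals $\iint_{\Omega_{9/10}}M_p$ are bounded, by Lemma~\ref{lem:locmom} in case (i) and by hypothesis in case (ii). By Theorem~\ref{thm:point}, $\|f\|_{0,q,7/8}$ is bounded for every $q$.

\emph{Step 2: first regularity.} Call $g$ \emph{controlled} if, for some $\eps>0$, the quantity $\|g\|_{\eps,q,r}+|g|_{2s+\eps,q,r}$ is bounded for all $q$ and all $r<3/4$. By Proposition~\ref{prop:IS}(a) and \eqref{eq:interp}, $\|f\|_{\eps,q,3/4}$ is bounded for some $\eps>0$ and all $q$. Since $\T f-\mathcal L_ff=c_ff$, part (b) and \eqref{eq:interp} show that $f$ is controlled.

\emph{Step 3: a bilinear bound.} If $h$ is controlled, then for all small $\eps>0$ and all $r<3/4$,
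\begin{equation}\label{eq:bilin}
\|Q(g,h)\|_{\eps,-2,r}+\|c_hg\|_{\eps,-2,r}\le C\|g\|_{\eps,d+3,r}.
\end{equation}
Indeed, Lemma~\ref{lem:rep} gives $|Q(g,h)|\le C\jap v^2\|\jap\cdot^{d+3}g\|_{L_v^\infty}\|h\|_{C^a_v}$ for $a>2s$. Let $\delta_z$ denote the increment by $z\in\R^{1+2d}$. By translation invariance,
\[
\delta_zQ(g,h)=Q(\delta_zg,h(\cdot+z))+Q(g,\delta_zh).
\]
For $a$ close to $2s$ and $\eps$ small, interpolation between the two norms of $h$ gives $\|\delta_zh\|_{C^a_v}\le C|z|^\eps$. This bounds the first term of \eqref{eq:bilin}. The second is handled by the same increment formula.

\emph{Step 4: induction.} Let $n\ge1$, and suppose that all derivatives of $f$ of order less than $n$ are controlled. For $|\beta|=n$ and $g=\partial^\beta f$,
\[
\T g-\mathcal L_fg=c_fg+[\T,\partial^\beta]f+\sum_{0\ne\beta'\le\beta}\binom\beta{\beta'}Q(\partial^{\beta'}f,\partial^{\beta-\beta'}f).
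\]
The commutator is a combination of derivatives of order $n$ with constant coefficients. Choose $\eps<s/3$ small enough for \eqref{eq:bilin}. Then the right side has norm $\|\cdot\|_{\eps,-2,r}$ at most $C\|f\|_{n+\eps,d+3,r}$.

Let $Y(r)=\|f\|_{n+s/3,-m,r}$, which is finite, and fix $r_*<3/4$. For $r_1<r_2\le r_*$, Proposition~\ref{prop:IS}(b), \eqref{eq:interp} and Step 1 give
\[
Y(r_1)\le C(r_2-r_1)^{-m}\,Y(r_2)^{\frac{n+\eps}{n+s/3}}\le\tfrac12Y(r_2)+C(r_2-r_1)^{-N}.
\]
By (I1), $Y(r)$ is bounded for every $r<3/4$. Then $\|f\|_{n+\eps,q,r}$ is bounded for every $q$, by \eqref{eq:interp}. One more use of Proposition~\ref{prop:IS}(b) and \eqref{eq:interp} shows that the derivatives of order $n$ are controlled. This closes the induction and proves \eqref{eq:main}.
\end{proof}

\section{A counterexample for $\gamma\le1$}\label{sec:counter}

In this section $s<1/2$ and $\gamma\le1$, so that $|\gamma|\le1$. We send a weak, fast beam into a Maxwellian on the torus $\mathbb T=(\R/10\mathbb Z)^d$. For this we need smooth solutions whose lifespan depends on only finitely many moments.

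\begin{lemma}\label{lem:exist}
There is $q_0\in\mathbb N$ such that for every $K$ there are $T_0,C>0$ with the following property. If $f_0\ge0$ is a Schwartz function on $\mathbb T\times\R^d$ with $\sum_{|\beta|\le q_0}\iint\jap v^{q_0}|\partial^\beta f_0|\le K$, then \eqref{eq:boltz} has a solution $f\ge0$ with initial value $f_0$, smooth on $[0,T_0]$ with values in the Schwartz class, and
\[
f+|\nabla_xf|\le C\jap v^{-d-3}.
\]
\end{lemma}

\begin{proof}
For $0<\delta\le1$, let $Q_\delta$ be the operator with the bounded kernel
\[
B_\delta=B\,\mathbf 1_{\{\vartheta>\delta\}}\,\varpi(|v-w|),\qquad\varpi(r)=(1+\delta r+\delta/r)^{-1}.
\]
Write $\|g\|_j=\int\jap v^j|g|\,dv$. Set $a=2/(1-2s)$, $m=2+2sa$, $k=m+d+3$ and $\mu=\jap v^k$. All constants below are independent of $\delta$.

\emph{Step 1: estimates in $v$.} For any $H$ and $w$,
\begin{equation}\label{eq:W11}
\iint B|H(v')-H(v)|\,d\sigma\,dv+\int|v-w|^\gamma|H|\,dv\le C\|\nabla H\|_0+C\jap w^m\|H\|_m .
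\end{equation}
The second term is handled by Sobolev's inequality, since $\gamma>-1$. For the first, fix $\vartheta$ and $\lambda\in[0,1]$. The distance from $v+\lambda(v'-v)$ to $w$ is a fixed multiple of $|v-w|$, with ratio in $[2^{-1/2},1]$, and its direction from $w$ is uniformly distributed. So this point can be used as integration variable at the cost of a constant. Where $|v-w|\le1$ or $\vartheta\le|v-w|^{-a}$, integrate $\nabla H$ along $[v,v']$; the angular integral of $B|v'-v|$ over this region is bounded. Elsewhere, bound the two values of $H$ separately; the angular integral of $B$ is then at most $C|v-w|^m$. This proves \eqref{eq:W11}.

Since $|r\varpi'(r)|\le1$, the decomposition of Lemma~\ref{lem:rep} holds for $Q_\delta$, with a zero-order coefficient bounded by $C|g|*|\cdot|^\gamma$. Write
\[
\mu(v)\big(h(v')-h(v)\big)=(\mu h)(v')-(\mu h)(v)+\big(\mu(v)-\mu(v')\big)h(v'),
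\]
and apply \eqref{eq:W11} to $H=\mu h$. After relabelling the velocities,
\begin{equation}\label{eq:E1}
\|Q_\delta(g,h)\|_k\le C\|g\|_m\big(\|\nabla h\|_k+\|h\|_{2k}\big)+\iiint B_\delta|g(v)||h(w)||\mu(w')-\mu(w)| .
\end{equation}
The last term is at most $C\|g\|_{k+1}\|h\|_{k+1}$. This loss of weight on $g$ disappears in the symmetrized operator. Indeed, for $f\ge0$ we have $\operatorname{sgn}(g)Q_\delta(f,g)\le Q_\delta(f,|g|)$. Combining \eqref{eq:weak}, \eqref{eq:E1} and \eqref{eq:povzner} gives
\begin{equation}\label{eq:E2}
\int\mu\operatorname{sgn}(g)\big[Q_\delta(f,g)+Q_\delta(g,f)\big]\,dv\le C\|g\|_k\big(\|\nabla f\|_k+\|f\|_{2k}\big).
\end{equation}

\emph{Step 2: uniform bounds.} With derivatives taken in $(x,v)$, let
\[
X_n=\sum_{|\beta|\le n}\int\|\partial^\beta f\|_k\,dx,\qquad Z_n=\sum_{|\beta|\le n}\int\|\partial^\beta f\|_{2k}\,dx,\qquad\mathcal M_q=\int M_q\,dx,
\]
and $n_0=2d+6$. As $B_\delta$ is bounded, Picard iteration gives a non-negative Schwartz solution of $\T f=Q_\delta(f,f)$, which persists while $X_{n_0}$ stays bounded.

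Let $n\ge n_0$, and differentiate the equation up to $n$ times. Use \eqref{eq:E2} for the two extreme terms in Leibniz's formula, and \eqref{eq:E1} for the others. In each product one factor carries at most $n/2+1$ derivatives. Since $W^{d,1}(\mathbb T)\subset L^\infty$ and $n/2+1+d\le n-2$, that factor is at most $CZ_{n-2}$ uniformly in $x$. Hence
\[
X_n'\le C(1+Z_{n-2})(X_n+Z_{n-1}).
\]
Interpolation on unit cubes in $v$ gives $Z_{n-1}\le C(X_n+\mathcal M_{(n+1)k})$. The proof of \eqref{eq:moments} gives $\mathcal M_q'\le C_qX_d\,\mathcal M_q$ for $q\ge3$.

Thus $Y=X_{n_0}+\mathcal M_{(n_0+1)k}$ satisfies $Y'\le C(1+Y)Y$. With $q_0\ge(n_0+1)k$, it stays bounded on an interval $[0,T_0]$ that depends only on $K$. On this interval Gronwall's lemma bounds every $\mathcal M_q$, and then every $X_n$ by induction on $n$. By interpolation, the solutions are bounded in the Schwartz class uniformly in $\delta$. So are their time derivatives, since \eqref{eq:E1} holds for all larger $k$. Ascoli's theorem lets us pass to the limit $\delta\to0$. The pointwise bound follows from the bound on $X_{n_0}$ and Sobolev's embedding.
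\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\emph{Step 1: the solution.} Let $\mathsf m$ be the standard Maxwellian and $e$ a unit vector. Let $0\le\zeta\in C_c^\infty(B_{1/8})$ have integral $1$. The data
\[
f_0(x,v)=\mathsf m(v)+R^{-q_0}\zeta(x+3e)\,\zeta(v-Re)
\]
satisfy the hypothesis of Lemma~\ref{lem:exist} with $K$ independent of $R\ge1$. For large $R$, the solution $f$ therefore exists up to $t_*=3/R$. The pointwise bound of the lemma controls $M_2$, the entropy density and $|\partial_t\rho|=|\nabla_x\cdot\int vf|$. As $\rho\ge1$ initially, \eqref{eq:H} holds on $[0,t_*]\times\mathbb T$ with $\Lambda$ independent of $R$.

For $|x|<2$ we have $f_0=\mathsf m$. The equation is local in $x$, so all time derivatives of $f$ vanish there at $t=0$. Extending $f$ by $\mathsf m$ to $t<0$ thus gives a smooth solution for $|x|<1$. We set $f_R(t)=f(t+t_*)$, which is a solution in $\Omega_1$.

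\emph{Step 2: the beam reaches the centre.} Let $0\le\xi\le1$ be smooth, supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. For $0\le t\le t_*$, define
\[
\psi=R^{-(q_0+2)\Phi},\qquad\Phi(t,x,v)=1-\xi\big(x+(t_*-t)v\big)\,\xi(v/R-e),
\]
where the first factor is periodized in $x$. Then $\T\psi=0$ and $|\nabla_v\Phi|\le C/R$. At $t=0$, $\psi=1$ on the support of the beam. The gradient bound gives
\[
\psi(v')-\psi(v)\ge-\psi(v)\min\big(1,\,C\vartheta|v-w|R^{-1}\log R\big).
\]
Since $\int b\min(1,A\vartheta)\,d\sigma\le CA^{2s}$ for all $A>0$, we get for $|v|\le2R$
\[
\mathcal A_w\psi(v)\ge-CR^\gamma(\log R)^{2s}\jap w^2\psi(v).
\]
For $|v|>2R$ the function $\psi$ is at its minimum, so $\mathcal A_w\psi(v)\ge0$. By \eqref{eq:weak} and Gronwall's lemma,
\[
\iint f(t_*)\psi(t_*)\ge R^{-q_0}\exp\big(-CR^{\gamma-1}(\log R)^{2s}\big)\ge2R^{-q_0-1}
\]
for large $R$, because $\gamma\le1$ and $2s<1$.

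Outside $\Sigma=\{|x|<1/2,\ |v-Re|<R/2\}$ we have $\psi(t_*)=R^{-q_0-2}$. The total mass is bounded, so $\iint_\Sigma f(t_*)\ge R^{-q_0-1}$. Let $j=q_0+d+2$. As $\mathsf m$ is exponentially small on $\Sigma$, there is $(x,v)\in\Sigma$ with
\[
f(t_*,x,v)-\mathsf m(v)\ge cR^{1-j}.
\]
Since $|v|\ge R/2$, this is the first bound of the theorem. By Taylor's formula at $t=0$, the left side is at most $t_*^j\sup_t|\partial_t^jf(t,x,v)|$. This gives the second bound.
\end{proof}

\begin{remark}
Some cases are left open. For $s\ge1/2$, Theorem~\ref{thm:main}(ii) applies, but we have not proved that its moment terms are necessary: Lemma~\ref{lem:exist} uses that $Q$ has order less than one. The endpoint $\gamma+2s=0$, and the values $\gamma\le-1$ in dimension $2$, are excluded by the choice of $\kappa$ in Section~\ref{sec:coer}. Finally, Theorem~\ref{thm:counter} detects the loss of decay and of regularity at large velocities. It does not determine how much regularity \eqref{eq:H} alone gives on bounded sets of velocities when $\gamma\le1$.
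\end{remark}

\end{document}
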